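# On Rees valuations, residue currents and Bernstein–Sato polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study an arbitrary ideal $\mathfrak a$ of holomorphic germs at $0\in\mathbb C^n$ by localizing on its blowup. If the analytic spread of $\mathfrak a$ is less than $n$, we show that the annihilator of the Bochner–Martinelli current of generic generators depends only on $\mathfrak a$ and the number of generators, and we identify it algebraically. We also show that every Rees valuation of $\mathfrak a$ gives a root of its Bernstein–Sato polynomial. This leads to a proof of the strong monodromy conjecture for all ideals in two variables and for all generic determinantal ideals.

## 1. Introduction

Let $\mathcal O$ be the ring of holomorphic germs at $0\in\mathbb C^n$, with maximal ideal $\mathfrak m$. Let $f=(f_1,\dots,f_m)$ generate a nonzero proper ideal $\mathfrak a$, whose zero set $V(\mathfrak a)$ may have any dimension. The analytic continuation of $|f|^{2\lambda}$ is tied to two much studied objects. One is the Bernstein–Sato polynomial of $\mathfrak a$. The other is the Bochner–Martinelli residue current of Passare–Tsikh–Yger [PTY],
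$$
R^f=\sum_{j=1}^{k}R^f_j,\qquad R^f_j=\bar\partial|f|^{2\lambda}\wedge\frac{\bar f\wedge(d\bar f)^{j-1}}{|f|^{2j}}\bigg|_{\lambda=0},\qquad k=\min(m,n).
$$
Here $\bar f=\sum\bar f_ie_i$, and $R_j^f$ takes values in $\Lambda^j\mathbb C^m$. By [PTY] and Andersson [A], its annihilator satisfies $\overline{\mathfrak a^k}\subseteq\operatorname{ann}R^f\subseteq\mathfrak a$.

For $V(\mathfrak a)=\{0\}$, Jonsson and Wulcan [JW] proved that $R^f$ is a sum of nonzero contributions, one for each Rees valuation of $\mathfrak a$. Motivated by the monomial case [W], they asked whether $\operatorname{ann}R^f$ depends only on $\mathfrak a$, and what this ideal would be algebraically. They noted that it can depend on $f$ when the zeros are not isolated, but regarded the known examples as pathological.

Let $\pi:X\to(\mathbb C^n,0)$ be the blowup of $\mathfrak a$, not normalized. Let $\omega_X$ be its dualizing sheaf, and let $f_0$ denote a local generator of $\mathfrak a\mathcal O_X$. With $dz=dz_1\wedge\dots\wedge dz_n$, put
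$$
\mathcal K_j(\mathfrak a)=\{h\in\mathcal O:\ h\,dz/f_0^{\,j}\text{ is a section of }\omega_X\text{ near }\pi^{-1}(0)\}.
$$
The analytic spread of $\mathfrak a$ is $\ell(\mathfrak a)=1+\dim\pi^{-1}(0)$. It is at most $\min(m,n)$.

**Theorem A.** *If $\ell(\mathfrak a)<n$, then a generic $m$-tuple $f$ of generators of $\mathfrak a$ satisfies*
$$
\operatorname{ann}R^f=\mathcal K_k(\mathfrak a),\qquad k=\min(m,n).
$$
*For arbitrary $\mathfrak a$, the ideal $\mathcal K_k(\mathfrak a)$ is the intersection of the annihilators of all generating $m$-tuples, and $\operatorname{ann}R^f/\mathcal K_k(\mathfrak a)$ has finite length for generic $f$.*

Genericity is meant in the sense of Baire; see Section 2. A coherent ideal sheaf has analytic spread less than $n$ outside a discrete set. Thus the question of [JW] has a generically positive answer at all other points. At an isolated zero the answer can be negative, and Proposition 5.1 says exactly when.

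The ideals $\mathcal K_j(\mathfrak a)$ are graded pieces of the canonical module of the Rees algebra. They occur in the work of Hyry–Smith [HS] and Polini–Ulrich [PU] on cores. Section 3 gives formulas for them.

Our second result shows that no Rees valuation is lost in the Bernstein–Sato polynomial either. Let $b_{\mathfrak a}(s)$ be the polynomial of Budur–Mustață–Saito [BMS], taken at the origin and normalized so that its largest root is minus the log canonical threshold. Let $p:Y\to(\mathbb C^n,0)$ be a log resolution of $\mathfrak a$. For a component $E$ of $p^{-1}(V(\mathfrak a))$ put
$$
N_E=\operatorname{ord}_E\mathfrak a,\qquad \nu_E=1+\operatorname{ord}_E(p^*dz).
$$

**Theorem B.** *If $\operatorname{ord}_E$ is a Rees valuation of $\mathfrak a$, then $-\nu_E/N_E$ is a root of $b_{\mathfrak a}$.*

Theorem 6.1 is a more general statement that includes multiplicities. By [BMS], jumping numbers that exceed the threshold by less than $1$ give roots. The numbers in Theorem B can lie far outside that range.

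The local topological zeta function of $\mathfrak a$, see [DL, VV1], is
$$
Z_{\mathfrak a}(s)=\sum_S\chi\big(E_S^\circ\cap p^{-1}(0)\big)\prod_{E\in S}\frac1{N_Es+\nu_E}.
$$
Here $S$ runs over sets of components, and $E_S^\circ$ consists of the points lying on exactly the members of $S$. The *strong monodromy conjecture* predicts that every pole of $Z_{\mathfrak a}$ is a root of $b_{\mathfrak a}$.

**Theorem C.** *The strong monodromy conjecture holds in each of the following cases.*

1. *$n=2$.*
2. *$\mathfrak a$ is generated by the minors of any fixed size of a generic or generic symmetric matrix, or by the Pfaffians of any fixed size of a generic skew-symmetric matrix.*
3. *The normalized blowup of $\mathfrak a$ is a log resolution.*

*In cases 1 and 3, $b_{\mathfrak a}Z_{\mathfrak a}$ is a polynomial. In cases 2 and 3 there is a log resolution for which every $-\nu_E/N_E$ is a root, so the motivic version of the conjecture holds too.*

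For plane curves the conjecture is due to Loeser [L]; see also Blanco [Bl] and, for tuples of curves, Tan [T]. For ideals in two variables, Van Proeyen and Veys [VV2] proved the weaker version about monodromy eigenvalues, which sees the poles only modulo $\mathbb Z$. The strong version was known for monomial ideals [HMY], and for maximal minors and submaximal Pfaffians [LRWW]. For determinantal ideals, see Docampo [Do] for zeta functions and Chen–Zuo [CZ] for the weaker version. To our knowledge Theorems A and B are new, as is Theorem C outside these cases.

The proofs share one idea. A test form on $\mathbb C^n$ cannot isolate a point of the blowup, but a function of $[f_1:\dots:f_m]$ can. In Theorem A such functions arise by varying the generators. In Theorem B they arise from the extra variables in the functional equation. Once we have localized, we use positivity as in [JW] and in the classical argument that the threshold gives a root [K, §10].

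Sections 2 and 3 contain preliminaries. Theorem A is proved in Section 4, and Section 5 treats isolated zeros. Theorems B and C are proved in Sections 6 and 7. Section 8 gives examples.

## 2. Residue currents on the blowup

### 2.1. Rees valuations

Fix a small ball $U$ about $0$ such that $f$ is holomorphic near $\overline U$. We realize $X$ as the closure of the graph of $[f]$ in $U\times\mathbb P^{m-1}$, and we write $w$ for homogeneous coordinates. The log resolution $p:Y\to U$ is taken to be an isomorphism outside $V(\mathfrak a)$. It factors through the normalization $\overline X$ of $X$.

A component $E$ of $p^{-1}(V(\mathfrak a))$ is a *Rees divisor* if its image in $X$ has dimension $n-1$. The corresponding valuations are the Rees valuations of $\mathfrak a$.

We use Barlet's description of $\omega_X$ [Ba]. It consists of the meromorphic $n$-forms whose principal value currents on $X$ are $\bar\partial$-closed. A meromorphic form that belongs to $\omega_X$ outside a set of codimension two belongs to $\omega_X$.

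### 2.2. The currents $T_h$

Write $\mathcal K=\mathcal K_k(\mathfrak a)$. For a holomorphic function $h$, and a test form $\Phi$ of bidegree $(0,n-1)$ on $U\times\mathbb P^{m-1}$ with values in $\mathcal O(-k)$, put
$$
T_h(\Phi)=\int_U\bar\partial|f|^{2\lambda}\wedge h\,dz\wedge\Phi(z,f(z))\Big|_{\lambda=0}.
$$
Here $\Phi$ is viewed as a form homogeneous of degree $-k$ in $w$. The current $T_h$ is $\bar\partial$ of the principal value of $h\,dz/f_0^k$ on $X$. It is unchanged if $|f|$ is multiplied by a smooth positive function. It is a Coleff–Herrera current, and has the following standard properties; see [Ba, Bj, AW].

**(T1)** $T_{gh}=gT_h$, and $T_h=0$ near $\pi^{-1}(0)$ if and only if $h\in\mathcal K$. The same condition at nearby points defines a coherent ideal sheaf, also denoted $\mathcal K$.

**(T2)** The support of $T_h$ is a union of images of Rees divisors. In particular it is empty or has pure dimension $n-1$.

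**(T3)** If a holomorphic function $g$ vanishes on this support, then $\bar gT_h=0$ and $d\bar g\wedge T_h=0$.

### 2.3. Changing the generators

Every generating $m$-tuple of $\mathfrak a$ has the form $Af$ with $A\in GL_m(\mathcal O)$. Let $\mathcal G$ be the group of invertible matrices that are holomorphic on $U$ and continuous on $\overline U$. It is an open subset of a Banach space. A property holds for *generic* generators if it holds for $Af$ for all $A$ in a countable intersection of open dense subsets of $\mathcal G$.

Put $H=A^{T}\bar A$ and
$$
u^H=\frac{H\bar w\wedge\big(\bar\partial(H\bar w)\big)^{k-1}}{(w\cdot H\bar w)^k}.
$$
This is a smooth form on $U\times\mathbb P^{m-1}$ with values in $\mathcal O(-k)\otimes\Lambda^k\mathbb C^m$. After a holomorphic change of frame, $u^H(z,f(z))$ is the kernel defining $R^{Af}_k$. Hence
$$
hR_k^{Af}=0\iff T_h(u^H\wedge\phi)=0\ \text{ for all test forms $\phi$ on $U$ of bidegree }(0,n-k).\tag{2.1}
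$$
The same reasoning shows that $\mathcal K_j(\mathfrak a)$ annihilates $R_j^{Af}$. Since $\mathcal K\subseteq\mathcal K_j(\mathfrak a)$ for $j\le k$, we get
$$
\mathcal K\subseteq\operatorname{ann}R^{Af}.\tag{2.2}
$$

## 3. The ideals $\mathcal K_j$

**Proposition 3.1.**

(a) *If $X$ is regular in codimension one, then $\mathcal K_j(\mathfrak a)$ consists of the $h$ such that $\operatorname{ord}_Eh>jN_E-\nu_E$ for all Rees divisors $E$.*

(b) *Suppose that $\mathfrak a$ is integral over an ideal $J\subseteq\mathfrak a$ generated by a regular sequence of length $q$. Then for $j\ge q$ and large $r$,*
$$
\mathcal K_j(\mathfrak a)=J^{r+j-q+1}:\mathfrak a^r .
$$

*Proof.* In (a) it suffices to check that $h\,dz/f_0^j$ is holomorphic at a general point of each Rees divisor. This is the stated inequality.

In (b), the blowup $X_J$ of $J$ is a local complete intersection. By adjunction, $\omega_{X_J}$ is generated by $dz/f_0^{q-1}$. The map $X\to X_J$ is finite and birational, so a form $\eta$ belongs to $\omega_X$ if and only if $\eta\,\mathcal O_X\subseteq\omega_{X_J}$. For large $r$, the sheaf $\mathcal O_X$ is generated over $\mathcal O_{X_J}$ by $\mathfrak a^r/f_0^r$. Thus $h\in\mathcal K_j(\mathfrak a)$ means that $h\mathfrak a^r$ consists of sections of $J^{r+j-q+1}\mathcal O_{X_J}$. Since $J$ is a complete intersection, these sections are the elements of $J^{r+j-q+1}$. ∎

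## 4. Proof of Theorem A

We begin with the density statement that allows us to localize. For a set $I=\{i_1<\dots<i_c\}$ let
$$
\Omega_I=\sum_{l}(-1)^{l-1}w_{i_l}\bigwedge_{q\ne l}dw_{i_q}.
$$

**Lemma 4.1.** *Let $1\le c\le k$. For $m\times m$ matrices $H,H_1,\dots,H_{k-c}$ with $\|H-\mathrm{Id}\|<1$, put*
$$
\Phi(H,H_\bullet)=\frac{H\bar w\wedge H_1\bar w\wedge\dots\wedge H_{k-c}\bar w\wedge(H\,d\bar w)^{c-1}}{(w\cdot H\bar w)^k}.
$$
*The components of these forms span a dense subspace of the smooth $\mathcal O(-k)$-valued $(0,c-1)$-forms on $\mathbb P^{m-1}$.*

*Proof.* Let $|I|=c$. Since $k\le m$, we can choose distinct indices $a_1,\dots,a_{k-c}\notin I$. Take $H_j\bar w=\bar w_{b_j}He_{a_j}$ with arbitrary $b_j$, and apply $\Lambda^kH^{-1}$. We find that the span contains $\bar w^\gamma\,\overline{\Omega}_I/(w\cdot H\bar w)^k$ for all $|\gamma|=k-c$.

Differentiating with respect to the entries of $H$ at the identity, we see that the closed span contains
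$$
\frac{w^\alpha\bar w^\beta}{|w|^{2|\alpha|}}\cdot\frac{\bar w^\gamma\,\overline\Omega_I}{|w|^{2k}},\qquad|\alpha|=|\beta|.
$$
The first factors span a dense subspace of $C^\infty(\mathbb P^{m-1})$, by polynomial approximation on the sphere and averaging over the circle. The second factors span the bundle at every point. ∎

Now fix an associated prime $P\neq\mathfrak m$ of $\mathcal K$. Put $Z=V(P)$, $d=\dim Z\ge1$ and $c=n-d$. Let $h_1,\dots,h_\rho\in\mathcal K:P$ be a maximal family whose classes modulo $\mathcal K$ are linearly independent over $\mathcal O/P$. By coherence they define an injective morphism
$$
\mathcal O_Z^\rho\to\mathcal O/\mathcal K\tag{4.1}
$$
near $0$.

Write $T_i=T_{h_i}$. These currents are annihilated by $P$. By (T3), over the smooth part of $Z$ they are therefore currents on $Z\times\mathbb P^{m-1}$. By (T2) we have $n-1\le d+m-1$, so $c\le k$.

Choose linear coordinates $z=(x,y)\in\mathbb C^d\times\mathbb C^c$ such that $x|_Z$ is finite. Call a point $z_0=(x_0,y_0)\in Z$ *regular* if

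- $Z$ is a graph over $x$ near $z_0$, and
- the restriction of $x\circ p$ to every intersection of components of $p^{-1}(V(\mathfrak a))$ is a submersion along $p^{-1}(z_0)$.

By Sard's theorem and properness, the regular points form an open dense subset of $Z$.

Near each point above a regular point, $Y$ has coordinates $(x,\sigma)$ in which $f_0$ is a unit times a monomial in $\sigma$. In these coordinates $T_i$ is computed by applying a fixed distribution in $\sigma$ to a smooth function of $(x,\sigma)$. Consequently, for a form $\Phi=\sum_L d\bar x_L\wedge\Phi^L$ on $Z\times\mathbb P^{m-1}$ and a test function $\chi$ supported near $x_0$,
$$
T_i(\chi\Phi)=\int\chi(x)\sum_L\big\langle\tau_i^L(x),\Phi^L(x,\cdot)\big\rangle\,dV(x).\tag{4.2}
$$
Here the $\tau_i^L(x)$ are currents on $\mathbb P^{m-1}$ that depend smoothly on $x$. Write $\tau_i(x)$ for the one with $L=\{1,\dots,d\}$. It acts on $(0,c-1)$-forms.

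**Lemma 4.2.** *The regular points at which $\tau_1(x_0),\dots,\tau_\rho(x_0)$ are linearly independent are dense in $Z$.*

*Proof.* Work over an open set of regular points. Let $F$ be the union of the supports of the $T_i$. Let $F^\circ$ be the set of smooth points of $F$ at which $x|_F$ is a submersion. It is dense in $F$ by (T2).

Near a point of $F^\circ$ choose coordinates $(x,v,\eta)$ on $Z\times\mathbb P^{m-1}$ with $F=\{\eta=0\}$. The local structure of Coleff–Herrera currents [Bj, A2] gives finite sums
$$
T_i=\sum_\beta a_{i\beta}(x,v)\,\bar\partial\Big[\frac1{\eta^{\beta+1}}\Big]\wedge dx\wedge dv\wedge d\eta
$$
with holomorphic coefficients. Let $M_x$ be the space of $g\in\mathbb C^\rho$ such that $\sum_ig_ia_{i\beta}=0$ for all $\beta$, at all points of $F^\circ$ over $x$. Every linear relation among the $\tau_i(x)$ belongs to $M_x$.

Choose $x_0$ at which $\dim M_x$ is minimal. Finitely many of the equations define $M_{x_0}$. They extend holomorphically to nearby $x$, where by minimality they define $M_x$. So the $M_x$ form a holomorphic vector bundle near $x_0$.

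If $g$ is a holomorphic section of this bundle and $h=\sum g_ih_i$, then $T_h$ vanishes near $F^\circ$. By (T2) it vanishes identically, and (4.1) gives $g=0$. Hence $M_{x_0}=0$. ∎

Let $r_i(x;A)$ be the smooth $\Lambda^k\mathbb C^m$-valued density obtained in (4.2) from
$$
\Phi=u^H\wedge d\bar x_{k-c+1}\wedge\dots\wedge d\bar x_d .
$$
By (2.1), if $\sum g_ih_i$ annihilates $R^{Af}$ near $z_0$, then $\sum g_i|_Z\,r_i(\cdot\,;A)=0$.

**Lemma 4.3.** *Let $z_0$ be as in Lemma 4.2. For all $A$ in an open dense subset of $\mathcal G$, the functions $r_i(\cdot\,;A)$ are linearly independent over the holomorphic germs at $x_0$.*

*Proof.* A relation with holomorphic coefficients is preserved by the operators $\partial_{\bar x}^\beta$. It is therefore enough that, for some $N$, the $\rho$ vectors
$$
\big(\partial_{\bar x}^\beta r_i(x_0;A)\big)_{|\beta|\le N}\tag{4.3}
$$
be linearly independent, since they then remain so near $x_0$. These vectors depend real-analytically on the $(N+1)$-jet of $A$ at $z_0$, and the space of invertible jets is connected. So it suffices to find one germ $A$ and one $N$ that work.

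For $g\in\mathbb C^\rho$ put
$$
\Theta_g(H,H_\bullet)=\sum g_i\langle\tau_i(x_0),\Phi(H,H_\bullet)\rangle .
$$
This function is holomorphic. By Lemmas 4.1 and 4.2 it is not identically zero if $g\ne0$. Hence there are finitely many points $(H,H_\bullet)$ at which no $\Theta_g$ with $g\neq0$ vanishes simultaneously. This property is stable under small perturbations of the points.

By Weierstrass approximation there is a polynomial matrix $H(\eta)$, $\eta\in\mathbb C^d$, with the following properties:

- $H(0)=\mathrm{Id}$;
- $\|H-\mathrm{Id}\|<1$ on the real segment from $0$ to $(1,0,\dots,0)$;
- along this segment, $(H,\partial_1H,\dots,\partial_{k-c}H)$ passes as close as we wish to each of the chosen points.

For $g\neq0$ the function
$$
\eta\mapsto\Theta_g\big(H(\eta),\partial_1H(\eta),\dots,\partial_{k-c}H(\eta)\big)\tag{4.4}
$$
is then holomorphic near the segment and not identically zero. So its Taylor series at $0$ is nonzero. Since $g$ ranges over a finite-dimensional space, there is an $N$ such that its $N$-jet is nonzero for every $g\ne0$.

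Put $B(\xi)=\overline{H(\bar\xi)}$ and $A_t(z)=B(t(x-x_0))$ for $t>0$. In the form $\Phi$ defining $r_i(\cdot\,;A_t)$, each differential of $\bar A_t$ contributes a factor $t$ and one of $d\bar x_1,\dots,d\bar x_{k-c}$. Therefore
$$
t^{-(k-c)}\sum_i g_i\,r_i(x_0+\xi/t;A_t)
$$
converges in $C^\infty$ near $\xi=0$ as $t\to\infty$. Up to a nonzero constant, the limit is $\Theta_g$ evaluated on $B^T\bar B$ and its derivatives in $\bar\xi_1,\dots,\bar\xi_{k-c}$.

When we take only antiholomorphic derivatives of the limit at $\xi=0$, we may replace $B^T$ by $B(0)^T=\mathrm{Id}$. These derivatives are thus the derivatives of (4.4) at $0$. It follows that the vectors (4.3) are independent for $A=A_t$ when $t$ is large. ∎

*Proof of Theorem A.* For each of the finitely many associated primes $P\ne\mathfrak m$ of $\mathcal K$, choose a sequence of points of $V(P)$ as in Lemma 4.2 that converges to $0$. Let $A$ satisfy the conclusion of Lemma 4.3 at all these points. This is a generic condition.

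By (2.2) we can form the module $\operatorname{ann}R^{Af}/\mathcal K$. Suppose that it has an associated prime $P\ne\mathfrak m$. Then $P$ is associated to $\mathcal K$, and there is $h\in\operatorname{ann}R^{Af}$ with $\mathcal K:h=P$. By maximality of the family $h_i$,
$$
g_0h\equiv\sum g_ih_i\pmod{\mathcal K}
$$
with $g_0\notin P$. Since $g_0h\notin\mathcal K$, not all of $g_1,\dots,g_\rho$ lie in $P$. But Lemma 4.3 shows that they vanish on open subsets of $Z$ arbitrarily close to $0$. As the germ $Z$ is irreducible, this is a contradiction. Thus $\operatorname{ann}R^{Af}/\mathcal K$ has finite length.

Next suppose that $h\notin\mathcal K$ and $\mathfrak mh\subseteq\mathcal K$. Then $T_h$ is a nonzero current on $\{0\}\times\mathbb P^{m-1}$, and (T2) forces $\ell(\mathfrak a)=n$. Hence, if $\ell(\mathfrak a)<n$, the module $\mathcal O/\mathcal K$ has no nonzero submodule of finite length. This proves the first assertion.

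Finally, suppose that the intersection of all the annihilators is larger than $\mathcal K$. By the above it contains such an $h$, and $k=n$. Taking $A$ constant in (2.1), we get $T_h(\Phi(H))=0$ for all Hermitian $H$ near the identity, where $c=k=n$. By holomorphy this holds for all $H$ with $\|H-\mathrm{Id}\|<1$. Lemma 4.1 gives $T_h=0$, a contradiction. ∎

## 5. Isolated zeros

In this section $V(\mathfrak a)=\{0\}$, so $k=n$. Let $\gamma(\mathfrak a)$ be the dimension of the space spanned by the restrictions of the forms $\Omega_I$, $|I|=n$, to the smooth part of $\pi^{-1}(0)$. These restrictions depend only on the classes of the $f_i$ in $\mathfrak a/\mathfrak m\mathfrak a$. Hence $\gamma(\mathfrak a)$ is independent of $f$.

**Proposition 5.1.** *The socle of $\mathcal O/\mathcal K_n(\mathfrak a)$ has dimension at least $\gamma(\mathfrak a)$. If equality holds, then $\operatorname{ann}R^f=\mathcal K_n(\mathfrak a)$ for all generators $f$. Otherwise this fails for all $f$, and $\operatorname{ann}R^f$ depends on $f$.*

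*Proof.* For a vector $\xi=(\xi_I)$ put $J_\xi=\sum\xi_I\operatorname{Jac}(f_I)$ and $\Omega_\xi=\sum\xi_I\Omega_I$. On $Y$,
$$
\frac{J_\xi\,dz}{f_0^n}=\frac{df_0}{f_0}\wedge\Omega_\xi(f/f_0)+\text{a holomorphic form}.
$$
By the Poincaré–Lelong formula, $T_{J_\xi}=\pm2\pi i\,[F]\wedge\Omega_\xi$, where $F$ is an effective cycle with support $\pi^{-1}(0)$. So the $J_\xi$ form a subspace $W$ of the socle, of dimension $\gamma(\mathfrak a)$.

The equality $\operatorname{ann}R^f=\mathcal K$ holds if and only if $h\mapsto hR^f$ is injective on the socle. There this map is given by the numbers $T_h(\overline\Omega_I/|w|^{2n})$.

If $\Omega_\xi$ vanishes on $F$, then $T_h(\overline\Omega_\xi/|w|^{2n})=0$ for all $h$, by the proof of [JW, Lemma 4.1]. So the map has rank at most $\gamma(\mathfrak a)$. It is injective on $W$, since $T_{J_\xi}(\overline\Omega_\xi/|w|^{2n})$ is a nonzero constant times $\int_F\Omega_\xi\wedge\overline\Omega_\xi/|w|^{2n}$. Thus it is injective exactly when $W$ is the whole socle.

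The last assertion follows because the intersection of all the annihilators is $\mathcal K$. ∎

## 6. Proof of Theorem B

We recall the definition of $b_{\mathfrak a}$ from [BMS]. Consider differential operators in $(z,t)\in\mathbb C^n\times\mathbb C^m$ with coefficients in $\mathcal O[t]$. Let $\mathcal I$ be the left ideal generated by
$$
t_i-f_i\qquad\text{and}\qquad D_j=\partial_{z_j}+\sum_i\frac{\partial f_i}{\partial z_j}\,\partial_{t_i}.
$$
Let $V^1$ be the span of the operators $a(z)\,\partial_z^\mu\, t^\alpha\partial_t^\beta$ with $|\alpha|>|\beta|$. Then $b_{\mathfrak a}$ is the monic polynomial of least degree such that
$$
b_{\mathfrak a}\Big(-\sum\partial_{t_i}t_i\Big)\in V^1+\mathcal I .
$$
We take $U$ so small that this relation holds on $U$.

Put $\theta=\sum t_i\partial_{t_i}$. Transposition preserves $V^1$, sends $-\sum\partial_{t_i}t_i$ to $\theta$, and sends $D_j$ to $-D_j$. Transposing the relation and restricting to the graph $t=f(z)$, we obtain operators $Q\in V^1$ and $Q_1,\dots,Q_n$ such that
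$$
\big(b_{\mathfrak a}(\theta)\psi\big)(z,f(z))=(Q\psi)(z,f(z))+\sum_j\frac{\partial}{\partial z_j}\Big[(Q_j\psi)(z,f(z))\Big].\tag{6.1}
$$
This identity is pointwise. It holds for every smooth function $\psi$ defined near a point of the graph.

Let $x\in\overline X$ lie over $V(\mathfrak a)\cap U$. Let $c(x)$ be the minimum of $\nu_E/N_E$ over the components $E$ whose image in $\overline X$ contains $x$. Let $r(x)$ be the largest number of components that attain this minimum and have a common point over $x$.

**Theorem 6.1.** *The polynomial $b_{\mathfrak a}(s)$ is divisible by $(s+c(x))^{r(x)}$.*

*Proof.* Let $x'$ be the image of $x$ in $U\times\mathbb P^{m-1}$. We may assume that $w_1\ne0$ at $x'$. Choose a small neighborhood $G$ of $x'$ in this chart, whose preimage in $\overline X$ is a disjoint union of neighborhoods of the finitely many points over $x'$. Let $B$ be the one containing $x$. By shrinking $G$, we arrange that $B$ meets the image of a component $E$ only if that image contains $x$.

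The set $B^\circ=B\setminus\{f_1=0\}$ is identified with an open and closed subset of
$$
\{z\in U\setminus V(\mathfrak a):(z,[f(z)])\in G\}.
$$
Take $\varphi\in C_c^\infty(G)$ with $\varphi\ge0$ and $\varphi(x')>0$, and put
$$
\psi=|t_1|^{2\lambda}\varphi(z,[t]).
$$
Then $\theta\psi=\lambda\psi$. Since each term of $Q$ raises the degree of homogeneity in $t$,
$$
Q\psi=t_1|t_1|^{2\lambda}\varphi_\lambda .
$$
Here $\varphi_\lambda$ is a polynomial in $\lambda$ and $t_1$ with coefficients in $C_c^\infty(G)$.

On $B^\circ$ the functions $|f_1|$ and $|f|$ are comparable. So for large $\operatorname{Re}\lambda$, the functions $(Q_j\psi)(z,f(z))$ on $B^\circ$ extend by zero to compactly supported $C^1$ functions on $U$. Integrating (6.1) over $B^\circ$ gives
$$
b_{\mathfrak a}(\lambda)\int_{B^\circ}|f_1|^{2\lambda}\varphi\,dV=\int_{B^\circ}f_1|f_1|^{2\lambda}\varphi_\lambda\,dV.\tag{6.2}
$$

Now pull back to $Y$. In local coordinates, $|f_1|^{2\lambda}dV$ is a nonvanishing factor times $\prod|\sigma_i|^{2(N_i\lambda+\nu_i-1)}$. The integral on the left is therefore holomorphic for $\operatorname{Re}\lambda>-c(x)$. The one on the right is holomorphic for $\operatorname{Re}\lambda>-c(x)-\frac12$.

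Let $\lambda$ be real and decrease to $-c(x)$. The left integrand is nonnegative, so the left integral is at least a positive constant times $(\lambda+c(x))^{-r(x)}$. The right side of (6.2) stays bounded. Hence $b_{\mathfrak a}$ vanishes to order at least $r(x)$ at $-c(x)$. ∎

*Proof of Theorem B.* The image of a Rees divisor $E$ in $\overline X$ is a divisor. Since $\overline X$ is normal, a general point $x$ of this image lies in the image of no other component. Thus $c(x)=\nu_E/N_E$, and Theorem 6.1 applies. ∎

## 7. Proof of Theorem C

### 7.1. The blowup is a log resolution

Take $Y=\overline X$. A pole $-c$ of order $r$ requires $r$ components with $\nu_E/N_E=c$ that meet over the origin. At a general point $x$ of their intersection, $c(x)=c$ and $r(x)=r$. By Theorem 6.1, $b_{\mathfrak a}Z_{\mathfrak a}$ is a polynomial. Every component is a Rees divisor, so every $-\nu_E/N_E$ is a root.

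### 7.2. Determinantal ideals

Let $\mathfrak a$ be generated by the $t\times t$ minors of a generic $a\times b$ matrix, where $t\le a\le b$. Blow up the origin. The ideal then becomes, locally, a power of the exceptional coordinate times the ideal of $(t-1)$-minors of a generic $(a-1)\times(b-1)$ matrix. Induction gives the usual log resolution, with components $E_1,\dots,E_t$.

Transversally to a general point of its center, $\mathfrak a$ is the ideal of $j$-minors of a generic $(a-t+j)\times(b-t+j)$ matrix, and $E_j$ comes from blowing up the origin. Thus $N_j=j$, and $\nu_j$ is the dimension of this smaller space of matrices. The same description holds for symmetric matrices. It also holds for the $2t\times2t$ Pfaffians of a skew-symmetric $a\times a$ matrix, where the smaller matrix has size $a-2t+2j$.

It follows that $E_j$ is a Rees divisor as soon as the map given by the $j$-minors, or by the Pfaffians of size $2j$, of the smaller matrix has injective differential at some point.

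For minors with $t<a$ this holds at $(\mathrm{Id}\ \ 0)$. Each off-diagonal entry of a tangent vector is, up to sign, the derivative of one minor. The derivatives of the principal minors are the sums of $j$ diagonal entries, and these determine the diagonal because $j<a-t+j$. This also covers symmetric matrices.

For Pfaffians with $2t\le a-2$, the map is $\omega\mapsto\omega^j$ on $2$-forms. Its differential $\eta\mapsto j\,\omega^{j-1}\wedge\eta$ is injective when $\omega$ has maximal rank, by the linear hard Lefschetz theorem.

In all these cases Theorem B shows that each $-\nu_j/N_j$ is a root. The remaining cases are maximal minors, submaximal Pfaffians, the symmetric determinant and the Pfaffian. For them it is known that $b_{\mathfrak a}(s)=\prod_j(s+\nu_j/N_j)$; see [LRWW, CSS].

### 7.3. Dimension two

Let $p$ be the minimal log resolution. Let $E$ be an exceptional curve, with data $(N,\nu)$, that meets the components $E_1,\dots,E_r$. Put $\alpha_i=\nu_i-N_i\nu/N$. Adjunction gives
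$$
\sum_{i=1}^r(\alpha_i-1)=-2+\frac{e\nu}{N},\tag{7.1}
$$
where $e\ge0$ is the degree of $\mathfrak a\mathcal O_Y$ on $E$. We have $e>0$ exactly when $E$ is a Rees divisor. We use the following result of Van Proeyen and Veys [VV1, §3]: on the minimal log resolution,
$$
\alpha_i<1\quad\text{for all }i.\tag{7.2}
$$

The next lemma adapts Loeser's period argument [L]. Its last step is a case of a lemma of Deligne and Mostow [DM, §2].

**Lemma 7.1.** *Suppose that $E$ is not a Rees divisor, that $r\ge3$, and that no $\alpha_i$ is zero. Then $b_{\mathfrak a}(-\nu/N)=0$.*

*Proof.* By (7.1), $\sum\alpha_i=r-2$. Together with (7.2) this gives $|\alpha_i|<1$, so no $\alpha_i$ is an integer.

The map $[f]$ is constant on $E$, so we may assume that $f_1$ generates $\mathfrak a\mathcal O_Y$ near $E$. Put $s=-\nu/N$ and apply (6.1) to $\psi=t_1^s$. We get
$$
b_{\mathfrak a}(s)\,f_1^s\,dz=f_1^{s+1}\varphi\,dz+d(f_1^s\eta).\tag{7.3}
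$$
Here $\varphi$ is holomorphic near $E$, and $\eta$ is a meromorphic $1$-form with poles along $\{f_1=0\}$.

Let $E^\circ=E\setminus\bigcup E_i$. Since $Ns$ is an integer, $f_1^s$ becomes single-valued on a finite unramified cyclic cover of a tubular neighborhood of $E^\circ$. The form $f_1^sdz$ has a simple pole along $E$, whereas $f_1^{s+1}\varphi\,dz$ has none. The residue $\omega$ of $f_1^sdz$ is a multivalued form on $E^\circ$. Near $E\cap E_i$ it equals $v^{\alpha_i-1}dv$ times a unit, in a local coordinate $v$.

Suppose that $b_{\mathfrak a}(s)\ne0$. Integrating (7.3) over Leray tubes shows that all periods of $\omega$ on the covering curve vanish. Thus $\omega=dG$. After averaging over the deck group, we may assume that $G$ has the same multipliers as $\omega$.

Since $\alpha_i$ is not an integer, $G$ equals $v^{\alpha_i}$ times a unit near $E\cap E_i$. So $dG/G$ is a meromorphic form on $E$, with residues $\alpha_i$ at these points and nonnegative residues elsewhere. This contradicts the residue theorem, because $\sum\alpha_i=r-2>0$. ∎

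Now let $-c$ be a pole of $Z_{\mathfrak a}$. Its order is at most two.

Suppose first that two components with ratio $\nu/N=c$ meet. By (7.1) and (7.2), on each exceptional curve $\alpha_i+\alpha_j\ge0$ for $i\ne j$. So if one neighbor of an exceptional curve has ratio at most that of the curve, then all the other neighbors have ratio at least that of the curve. The ratios are therefore nondecreasing along every path in the dual tree leading away from the two components. Hence $c$ is the smallest ratio. Theorem 6.1, applied at the image of the intersection point, shows that $-c$ is a root of multiplicity at least two.

Otherwise the pole is simple. If some Rees divisor has ratio $c$, then Theorem B applies. This includes the non-exceptional components. If not, the residue of $Z_{\mathfrak a}$ at $-c$ is the sum of the numbers
$$
\frac1N\Big(2-r+\sum_{i=1}^r\frac1{\alpha_i}\Big)
$$
over the exceptional curves with ratio $c$. For these curves $e=0$. By (7.1), $r\geq 1$ and the displayed number vanishes when $r\le2$. So one of the curves has $r\ge3$, and Lemma 7.1 applies. This completes the proof of Theorem C. ∎

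## 8. Examples

**Example 8.1.** Let $\mathfrak a$ be a complete intersection of codimension $q<n$. By Theorem A and Proposition 3.1(b), a generic generating $m$-tuple satisfies
$$
\operatorname{ann}R^f=\mathfrak a^{\min(m,n)-q+1}.
$$
For $m=q$ this is the classical duality principle. For $\mathfrak a=(z_1)$ in $\mathbb C^2$, the pair $(z_1,z_1z_2)$ has annihilator $(z_1^2)$, while $(z_1,0)$ has annihilator $(z_1)$. So genericity is needed, and it is the second pair that is exceptional.

**Example 8.2.** Let $\mathfrak a$ be generated by the three maximal minors of a generic $2\times3$ matrix. Then $\ell(\mathfrak a)=3<6$. The blowup is smooth and has one Rees divisor, with $N=1$ and $\nu=2$. By Proposition 3.1(a), the annihilator for a generic generating triple is the symbolic square of $\mathfrak a$.

**Example 8.3.** For $\mathfrak a=\mathfrak m^d$ we have $\mathcal K_n(\mathfrak a)=\mathfrak m^{nd-n+1}$. The socle is an irreducible representation of $GL_n$, so it is spanned by Jacobians. By Proposition 5.1, all generators give the same annihilator. This explains the computation in [JW, Example 8.3].

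On the other hand, let $\mathfrak a=(z_1^2,z_2^3,z_1z_2^2)$. Its blowup is normal, with one Rees valuation. This valuation is monomial with weights $(3,2)$, so $N=6$ and $\nu=5$. Thus $\mathcal K_2(\mathfrak a)=\mathfrak m\mathfrak a$, and the socle has dimension three. The fiber $\pi^{-1}(0)$ is a line, so $\gamma(\mathfrak a)=1$. Hence the annihilator depends on the generators and is never $\mathcal K_2(\mathfrak a)$. The hypothesis on $\ell(\mathfrak a)$ in Theorem A therefore cannot be dropped.

**Example 8.4.** For the $4\times4$ minors of a generic $5\times5$ matrix, Theorem B gives the roots
$$
-4,\quad-\tfrac92,\quad-\tfrac{16}3,\quad-\tfrac{25}4 .
$$
The log canonical threshold is $4$. So the last two roots lie outside the range covered by the jumping number criterion of [BMS].

**Example 8.5.** Let $\mathfrak a$ be any ideal. Choose a log resolution that is the blowup of an ideal $\mathfrak b$ with $V(\mathfrak b)\subseteq V(\mathfrak a)$. It is then also the blowup of $\mathfrak a^j\mathfrak b$ for every $j\ge1$. By Theorem C, all these ideals satisfy the strong monodromy conjecture. This does not give the conjecture for $\mathfrak a$ itself, since Theorem B says nothing about components that are contracted in the blowup of $\mathfrak a$.
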